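\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\tref}[1]{Theorem~\ref{#1}}
\newcommand{\pref}[1]{Proposition~\ref{#1}}
\newcommand{\lref}[1]{Lemma~\ref{#1}}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title{The radius of building-like spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an $n$-dimensional building-like space of radius larger than
$(1-3^{-n})\pi$ is a building. For no $n\geq 2$ can this threshold be lowered
to $\frac\pi2$. This answers a question of Kleiner and Leeb on convex subsets
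of spherical buildings in the negative.
\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the question of how large a convex subset of a
spherical building can be without being a building. We work in the class of
\emph{building-like} spaces, introduced by Balser and Lytchak in \cite{BL06}.
These are the CAT(1) spaces $X$ of finite geometric dimension with the
following property:

$(*)$ Every $x\in X$ has a neighborhood $U$ such that all triangles $xyz$
with $y\in U$ and $z\in X$ are spherical.

All closed convex subsets of spherical buildings belong to this class. The main
theorem of \cite{BL06} lists five conditions, each of which singles out the
buildings among the building-like spaces. The last of them asks that the radius
of $X$ be $\pi$. If $X$ is not a building, the proof bounds $\pi-\rad(X)$ from
below by the size of a ball of regular points, a quantity that depends on $X$.
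Our first result replaces this condition by a gap that depends only on the
dimension.

\begin{thm}\label{gap}
Let $X$ be an $n$-dimensional building-like space. Then the following are
equivalent:
\begin{enumerate}
\item $X$ is a building;
\item $\rad(X)>(1-3^{-n})\pi$.
\end{enumerate}
If $X$ is compact, they are also equivalent to
\begin{enumerate}
\item[(3)] $\rad(X)>(1-2^{-n})\pi$.
\end{enumerate}
\end{thm}

The threshold one would hope for is $\frac\pi2$. It is the correct one for
convex subsets of spheres, and in dimension one \cite[Ex.\ 4.2]{BL06}. Kleiner
and Leeb asked whether every convex subset of a spherical building is a
subbuilding or has radius at most $\frac\pi2$; see \cite[Question 1.5]{KL06},
\cite[Question 1.1]{LR11} and \cite{RC14}, where this is also called a
conjecture. Ramos-Cuevas \cite{RC14} confirmed it for convex subcomplexes in
type $A_n$, for top-dimensional convex subcomplexes in type $D_n$, and for large
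classes of fixed point sets of isometries. It also holds for $n$-dimensional
subsets that contain a round $(n-1)$-sphere \cite[L.\ 6.4]{BL06}. Our second
result shows that the answer is negative from dimension two on.

\begin{thm}\label{example}
Let $G$ be a thick spherical building of dimension $n\geq2$ which is not a
spherical join of $0$-dimensional buildings. Then $G$ has an $n$-dimensional
closed convex subset $X$ such that:
\begin{enumerate}
\item $X$ is not a building;
\item $\rad(X)>\frac\pi2$, and no ball of radius $\frac\pi2$ in $G$
contains $X$.
\end{enumerate}
If $n=2$, then $X$ can be chosen to contain no pair of antipodes.
\end{thm}

\begin{rem}
The theorem applies to every irreducible thick building of dimension at least
two, for instance to the flag complex of the projective $3$-space over the field
with two elements. In particular there are compact examples, and the theorem of
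Ramos-Cuevas in type $A_n$ does not extend from subcomplexes to arbitrary convex
subsets.
\end{rem}

Together with the one-dimensional case, the two theorems give:

\begin{cor}\label{rn}
Let $r_n$ be the supremum of the radii of the $n$-dimensional building-like
spaces that are not buildings. Then $r_1=\frac\pi2$, and
\[
\tfrac\pi2<r_n\leq(1-3^{-n})\pi\qquad\text{for all } n\geq2 .
\]
\end{cor}

\tref{gap} is a consequence of an inequality of Jung type, in which the property
$(*)$ plays no role.

\begin{thm}\label{jung}
Let $X$ be a CAT(1) space of dimension at most $n$. Assume that the points
without antipodes are dense in $X$, as is the case if $\diam(X)<\pi$. Then
\[
\rad(X)\leq(1-3^{-n})\diam(X).
\]
If $X$ is compact, then $\rad(X)\leq(1-2^{-n})\diam(X)$.
\end{thm}

\begin{rem}
In the range where balls are convex, much better estimates are known, see
\cite{LS97}, \cite{FNS06} and \cite{CL10}. Beyond this range the closest earlier
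result is \cite[Thm.\ 1.3]{BL05}. There a limiting argument yields
$\diam(X)\geq(1+\varepsilon)\rad(X)$ for all CAT(1) spaces of dimension at most
$n$ and radius at most $r<\pi$, with an unspecified
$\varepsilon=\varepsilon(r,n)>0$. By \tref{jung} one can take
$\varepsilon=\min\{3^{-n},\frac\pi r-1\}$.
\end{rem}

\begin{rem}
We do not determine $r_n$ for $n\geq2$, and we do not know whether
$\sup_n r_n<\pi$. Much of the interest in the question of Kleiner and Leeb comes
from the center conjecture: a finite-dimensional CAT(1) space of radius at most
$\frac\pi2$ has a point fixed by all its isometries \cite{BL05}. For convex
subcomplexes of thick buildings the center conjecture is a theorem
(\cite{MT06}, \cite{LR11}, \cite{RC13}). Our examples do not disprove its
version for general convex subsets, which holds in dimension two by
\cite[Thm.\ 1.1]{BL05}. They show that this version cannot be deduced from the
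radius bound $\frac\pi2$.
\end{rem}

The paper is organized as follows. In Section \ref{radii} we prove \tref{jung}
and \tref{gap}, by turning a large radius into a self-map without fixed points.
In Section \ref{hemi} we prove \tref{example}, by moving the boundary of a ball
of radius $\frac\pi2$ outwards at three points without losing convexity. These
two sections do not depend on each other.

\section{Preliminaries}
\subsection{Notations}
We write $d$ for the metric and $B_r(x)$ for closed balls. The radius of a
non-empty metric space $X$ is
$\rad(X)=\inf_{x\in X}\sup_{z\in X}d(x,z)$. The spherical join of $X$ and $Z$ is
written $X*Z$.

\subsection{CAT(1) spaces}\label{cat}
Our reference is \cite{BH99}. CAT(1) spaces are assumed to be complete. Two
points are \emph{antipodes} if their distance is at least $\pi$. Any other pair
is joined by a unique geodesic, which depends continuously on its endpoints. A
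subset is \emph{convex} if it contains these geodesics for all such pairs of its
points. Balls of radius less than $\frac\pi2$ are convex. The link at $x$ is
denoted by $S_x$.

Dimension means geometric dimension. By \cite[Thm.\ A]{Kl99} it equals the
supremum of the topological dimensions of the compact subsets.

\subsection{Buildings}\label{build}
For spherical buildings we refer to \cite[sect.\ 3]{KL97} and \cite{AB08}. In a
\emph{thick} building the chambers are simplices and every panel lies in at
least three chambers.

Let $G$ be a thick building of dimension $n$, and let $V$ be the Euclidean cone
over $G$, with tip $0$. It is a CAT(0) space with unit sphere $G$, and a closed
convex subcone of $V$ meets $G$ in a closed convex subset. Set $|x|=d(0,x)$ and
$\langle x,y\rangle=|x||y|\cos\angle_0(x,y)$. For each $\xi\in V$ the function
$\langle\xi,\cdot\rangle$ is concave on $V$, being a non-positive multiple of a
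Busemann function. We use the same letter for a chamber or an apartment and for
the cone over it.

Fix a chamber $C$, and let $\cA$ be the set of apartments containing $C$. Every
chamber lies in a member of $\cA$. Identify each $A\in\cA$ isometrically with
$\R^{n+1}$, in such a way that all identifications agree on $C$. They fit
together to the retraction $\rho:V\to\R^{n+1}$ centered at $C$. This map
preserves norms, is $1$-Lipschitz and satisfies
\begin{equation}\label{retr}
\langle\xi,x\rangle=\langle\xi,\rho x\rangle
\qquad\text{for } \xi\in C,\ x\in V.
\end{equation}
For $A,A'\in\cA$ the set $A\cap A'$ is an intersection of closed half-apartments
of $A$. This gives:

\begin{lem}\label{hull}
Let $A,A'\in\cA$ and $x\in A\cap A'$. Let $C'$ be a chamber of $A$ such that
every wall of $A$ separating $C'$ from $C$ has $x$ strictly on the side
of $C'$. Then $C'\subset A'$. \qed
\end{lem}

\section{Radii of CAT(1) spaces}\label{radii}
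Until the last subsection, $X$ is a space as in \tref{jung}. We denote by
$\Omega$ the dense set of points without antipodes, and set
$D=\diam(X)\leq\pi$. We may assume $D>0$.

If the radius is close to $D$, then every point has a point almost at distance
$D$ from it. We will interpolate between such far points in a continuous way.
The idea of letting the dimension bound the number of interpolations is familiar
from Michael's selection theorem \cite{Mi56}.

\subsection{Iterated cones}
Fix a base point $z_0\in X$. A finite list $x_1,\dots,x_k$ of points of $\Omega$
defines a continuous map $\Phi:[0,1]^k\to X$ as follows. Given
$t=(t_1,\dots,t_k)$, let $z_j$ be the point on the geodesic $z_{j-1}x_j$ with
$d(z_{j-1},z_j)=t_j\,d(z_{j-1},x_j)$, and put $\Phi(t)=z_k$. We call the $j$-th
step \emph{full} if $t_j=1$, and \emph{partial} if $0<t_j<1$. After a full step
we have $z_j=x_j$.

\begin{lem}\label{steps}
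Let $y,z\in X$. Let $z'$ be obtained from $z$ by $s\geq0$ steps, the $l$-th of
which is directed to a point at distance at least $D-\epsilon_l$ from $y$. Then
\[
2^s\,d(y,z')\geq d(y,z)-\sum_{l=1}^s2^{l-1}\epsilon_l .
\]
\end{lem}

\begin{proof}
If $z'$ lies on the geodesic $zx$ and $d(y,x)\geq D-\epsilon$, then
\[
2d(y,z')\geq d(y,z)+d(y,x)-d(z,x)\geq d(y,z)-\epsilon .
\]
The claim follows by induction on $s$.
\end{proof}

The next two lemmas are standard. The first is a form of Schauder's theorem.

\begin{lem}\label{schauder}
A continuous map $f:X\to X$ whose image lies in a compact set $K$ has a fixed
point.
\end{lem}

\begin{proof}
Let $0<\varepsilon<\frac\pi4$. Cover $K$ by balls
$B_\varepsilon(x_1),\dots,B_\varepsilon(x_k)$ with centers in $\Omega$. Choose a
continuous map $t:X\to[0,1]^k$ with $t_j=1$ on $B_\varepsilon(x_j)$ and $t_j=0$
outside $B_{2\varepsilon}(x_j)$. For $z\in K$, some step in the construction of
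$\Phi(t(z))$ is full, and from this step on we stay in the convex ball
$B_{2\varepsilon}(z)$. Hence $d(z,\Phi(t(z)))\leq2\varepsilon$.

By Brouwer's theorem $t\circ f\circ\Phi$ has a fixed point $\tau\in[0,1]^k$. The
point $y=\Phi(\tau)$ satisfies $y=\Phi(t(f(y)))$, so
$d(y,f(y))\leq2\varepsilon$. Now let $\varepsilon\to0$ and use the compactness
of $K$.
\end{proof}

\begin{lem}\label{skeleton}
Let $K\subset X$ be compact, and for $j=1,\dots,k$ let $F_j^0,F_j^1$ be disjoint
closed subsets of $K$. Then there is a continuous map $t:X\to[0,1]^k$ with
$t_j=0$ on $F_j^0$ and $t_j=1$ on $F_j^1$, such that for each $y\in K$ at most
$n$ of the numbers $t_j(y)$ lie in $(0,1)$.
\end{lem}

\begin{proof}
Start with any continuous $t:K\to[0,1]^k$ that has the prescribed values. Assume
that its image lies in the $s$-skeleton of the cube, $s>n$, and let $Q$ be an
$s$-dimensional face. The compact set $t^{-1}(Q)$ has topological dimension at
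most $n\leq s-1$. Thus every map from a closed subset of it to $S^{s-1}$ extends
to the whole set \cite[Thm.\ VI.4]{HW41}. We can therefore replace $t$ on
$t^{-1}(Q)$ by a map to $\partial Q$, keeping it on $t^{-1}(\partial Q)$. This
changes no coordinate that is equal to $0$ or $1$. After finitely many such
changes the image lies in the $n$-skeleton. Finally extend $t$ to $X$ by
Tietze's theorem.
\end{proof}

\subsection{The compact case}
We begin with the simpler statement.

\begin{proof}[Proof of \tref{jung} for compact $X$]
Set $e=2^{-n}D$ and assume that $\rad(X)>D-e+\sigma$ for some $\sigma>0$. By
compactness there are $x_1,\dots,x_k\in\Omega$ such that the sets
$F_j^1=\{d(\cdot,x_j)\geq D-e+\sigma\}$ cover $X$. Put
$F_j^0=\{d(\cdot,x_j)\leq D-e\}$, choose $t$ by \lref{skeleton} with $K=X$, and
set $f=\Phi\circ t$.

Let $y\in X$. The last full step in the construction of $f(y)$ ends at a point
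$z$ with $d(y,z)>D-e=(2^n-1)e$. It is followed by at most $n$ partial steps, all
directed to points at distance more than $D-e$ from $y$. \lref{steps} gives
$f(y)\neq y$, which contradicts \lref{schauder}.
\end{proof}

\subsection{The general case}
Without compactness, finitely many far points need not serve all of $X$. We
choose them in $n+1$ blocks, each serving the compact set spanned by the
previous blocks.

\begin{proof}[Proof of \tref{jung} in general]
Set $\delta=3^{-n}D$ and assume that $\rad(X)>D-\delta+\sigma$ for some
$\sigma>0$. Consider the decreasing sequence
\[
e_i=\tfrac12(3^{n-i}+1)\,\delta,\qquad i=0,\dots,n .
\]
Summing geometric series, and using $D-e_0=e_0-\delta$, we obtain
\begin{equation}\label{budget}
\sum_{l=1}^{n-i}2^{l-1}e_{i+l}=e_i-\delta\leq D-e_0
\qquad\text{for } i=0,\dots,n.
\end{equation}

Put $K_0=\{z_0\}$. If $i\leq n$ and the compact set $K_i$ has been defined,
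choose a finite list of points of $\Omega$, called \emph{block $i$}, such that
each point of $K_i$ has distance more than $D-\delta+\sigma$ from one of them.
Let $K_{i+1}$ be the image of the map $\Phi$ defined by the blocks $0,\dots,i$,
taken in this order.

Now let $x_1,\dots,x_k$ be the list formed by all $n+1$ blocks, $\Phi$ the
corresponding map and $K=K_{n+1}$ its image. For $x_j$ in block $i$ set
\begin{align*}
F_j^0&=\{y\in K: d(y,x_j)\leq D-e_i\},\\
F_j^1&=\{y\in K: d(y,x_j)\geq D-e_i+\sigma\}.
\end{align*}
Choose $t$ by \lref{skeleton} and put $f=\Phi\circ t:X\to K$. By \lref{schauder}
there is a point $y\in K$ with $f(y)=y$. We examine the steps in the
construction of $f(y)$.

Let $N_l$ be the number of partial steps in block $l$, so that
$N_0+\dots+N_n\leq n$. Let $i\in\{0,\dots,n\}$ be maximal with
$N_0+\dots+N_{i-1}\geq i$, the empty sum being $0$. For $i\leq l\leq n$ we then
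have $N_0+\dots+N_l\leq l$, and therefore $N_i+\dots+N_l\leq l-i$. Thus block
$i$ contains no partial step, and the $l$-th partial step after block $i$
belongs to a block with number at least $i+l$.

Suppose first that no step in the blocks $i,\dots,n$ is full. Then $t_j(y)=0$
throughout block $i$, so the point $z$ reached at the end of this block lies in
$K_i$. Some $x_j$ in block $i$ satisfies $d(z,x_j)>D-\delta+\sigma$, while
$d(y,x_j)<D-e_i+\sigma$ since $y\notin F_j^1$. Hence $d(y,z)>e_i-\delta$.

Otherwise let $z=x_j$ be the point reached by the last full step. Since
$y\notin F_j^0$, we get $d(y,z)>D-e_0\geq e_i-\delta$ from \eqref{budget}.

In both cases $f(y)$ is obtained from $z$ by at most $n-i$ partial steps. The
$l$-th of them belongs to a block with number at least $i+l$, so it is directed
to a point at distance more than $D-e_{i+l}$ from $y$. Now \lref{steps} and
\eqref{budget} give $d(y,f(y))>0$, a contradiction.
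\end{proof}

\subsection{Characterization of buildings}

\begin{proof}[Proof of \tref{gap}]
A building has radius $\pi$. Let $X$ be building-like but not a building. The
regular points of $X$, i.e. the points with link $S^{n-1}$, are dense by
\cite[Prop.\ 6.2]{BL06}, and none of them has an antipode by
\cite[Subsection 6.3]{BL06}. So \tref{jung} applies, and $\diam(X)\leq\pi$.
\end{proof}

\section{Perturbed hemispheres}\label{hemi}
The main work for \tref{example} is in dimension two. Until the last subsection
we assume $n=2$, and we use the notation of Subsection \ref{build}.

For a unit vector $o$ in the interior of $C$ put $h=\langle o,\cdot\rangle$. By
\eqref{retr} we have $h=h\circ\rho$, and $\{h\geq0\}$ is the cone over
$B_{\pi/2}(o)$. Our example will have the form $\{h\geq\eta\psi\}$ with a small
$\eta>0$. The function $\psi$ will be convex on each apartment of $\cA$. It will
nevertheless be negative at three points of the equator $\{h=0\}$ whose images
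under $\rho$ surround the origin. The device of defining a function apartment by
apartment and checking that the definitions agree appears, for the opposite
purpose, in \cite{RC14}.

\subsection{Coordinates}
Let $\alpha_1,\alpha_2,\alpha_3\in\R^3$ be the inner unit normals of $C$. Their
mutual scalar products are non-positive. Since $G$ is not a join of
$0$-dimensional buildings, we can number them so that
$\langle\alpha_2,\alpha_3\rangle=-\cos\frac\pi m$ with $m\geq3$.

Write $o=k_1\alpha_1+k_2\alpha_2+k_3\alpha_3$. As for every interior point of a
Weyl chamber, all $k_i$ are positive. We choose $o$ with $k_2\neq k_3$, and may
then assume $k_3<k_2$. On $\R^3$ we use the coordinates
\[
a=k_1\langle\alpha_1,\cdot\rangle,\qquad
b=k_2\langle\alpha_2,\cdot\rangle,\qquad
c=k_3\langle\alpha_3,\cdot\rangle .
\]
Thus $C=\{a,b,c\geq0\}$ and $h=a+b+c$. The reflection in the wall $\{c=0\}$
takes $\alpha_2$ to $\alpha_2+2\cos\frac\pi m\cdot\alpha_3$. The wall orthogonal
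to this vector is $\{\gamma=0\}$, where
\[
\gamma=c+\lambda b,\qquad\lambda=\frac{k_3}{2k_2\cos\frac\pi m}.
\]
From $0<\langle o,\alpha_3\rangle\leq k_3-k_2\cos\frac\pi m$ and $k_3<k_2$ we
get $\frac12<\lambda<1$. In particular $\lambda<\frac1{2-\lambda}<1$, and we can
fix numbers
\begin{equation}\label{param}
\tfrac12<\lambda<q<\nu<p<\mu<\frac1{2-\lambda},
\qquad w=\frac{1-\lambda}{1-\mu}.
\end{equation}
Note that $w>1$ and $w\mu<1$.

\subsection{Five chambers} \label{chambers}
In an apartment $A\in\cA$, the chambers that contain the edge $C\cap\{b=c=0\}$
of the cone $C$ form a cycle of length $2m$. It consists of two galleries
\[
C,L_1(A),\dots,L_m(A)\qquad\text{and}\qquad C,R_1(A),\dots,R_m(A)=L_m(A),
\]
which start by crossing $\{b=0\}$ and $\{c=0\}$, respectively. Let $T(A)$ be the
chamber of $A$ adjacent to $C$ along $\{a=0\}$.

The chamber $R_2(A)$ is separated from $C$ only by the walls $\{c=0\}$ and
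$\{\gamma=0\}$. The $m-1$ walls that separate $L_{m-1}(A)$ from $C$ are the zero
sets of non-negative linear combinations of $b$ and $\gamma$. Hence \lref{hull}
gives the following implications for $x\in A\cap A'$, where the linear forms are
evaluated at $\rho x$:
\begin{equation}\label{determ}
\begin{aligned}
a<0\ &\Rightarrow\ T(A)=T(A'),\\
b<0\ &\Rightarrow\ L_1(A)=L_1(A'),\\
c<0\ &\Rightarrow\ R_1(A)=R_1(A'),\\
b<0,\ \gamma<0\ &\Rightarrow\ L_{m-1}(A)=L_{m-1}(A'),\\
c<0,\ \gamma<0\ &\Rightarrow\ R_2(A)=R_2(A').
\end{aligned}
\end{equation}

Fix $A_1\in\cA$ and set $L=L_1(A_1)$, $L'=L_{m-1}(A_1)$ and $R=R_1(A_1)$. By
thickness there is a chamber $\tilde R\neq C,R$ containing the panel $C\cap R$.
The gallery $\tilde R,C,L,\dots,L'$ has length $m$, so its ends are opposite in
the generalized $m$-gon that contains it. They lie on only one cycle of length
$2m$ of this $m$-gon. Therefore $R_2(A)$ is the same chamber for all $A\in\cA$
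containing $\tilde R$ and $L'$. Using thickness again, let $R'$ be a third
chamber at the panel shared by this chamber and $\tilde R$. An apartment
$A\in\cA$ containing $R'$ has $R_1(A)=\tilde R$ and $R_2(A)=R'$. Consequently
\begin{equation}\label{excl}
R'\subset A\ \Rightarrow\ R\not\subset A\ \text{ and }\ L'\not\subset A .
\end{equation}

Choose $A_2\in\cA$ containing $R'$, and set $T=T(A_2)$. Finally choose chambers
$\tilde T\neq C,T$ and $\tilde L\neq C,L$ at the panels $C\cap T$ and $C\cap L$,
and an apartment $A_3$ containing both. The gallery $\tilde T,C,\tilde L$ is
minimal, so $A_3\in\cA$. This apartment contains neither $T$ nor $L$.

\subsection{Seven linear forms}
To each $A\in\cA$ we assign a set of indices $I(A)\subset\{1,\dots,7\}$, and to
each $i\in I(A)$ an open cone $O_i(A)\subset\R^3$, by the following table. The
linear forms $f_i$ do not depend on $A$.
\[
\begin{array}{l|l|l}
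\text{form}& i\in I(A)\text{ iff}&O_i(A)\\ \hline
f_1=c+\mu b&T\subset A&a<0\\
f_2=b+\nu c&T\not\subset A&a<0\\ \hline
f_3=q(c-b)&L\subset A&b<0\\
f_4=-(b+\nu c)&L'\not\subset A&
 b<0,\text{ and also }\gamma<0\text{ if }L\subset A\\ \hline
f_5=p(b-c)&R\subset A&c<0\\
f_6=-(c+\lambda b)&R\not\subset A\text{ and }R'\not\subset A&c<0,\ \gamma<0\\
f_7=-w(c+\mu b)&R'\subset A&c<0,\ \gamma<0
\end{array}
\]
We refer to the three parts of the table as the $a$-group, the $b$-group and the
$c$-group. Each $I(A)$ meets all three groups, because $L'\subset A$ implies
$L\subset A$. By \eqref{excl},
\begin{equation}\label{sevenfour}
7\in I(A)\ \Rightarrow\ 4\in I(A).
\end{equation}

\begin{lem}\label{transfer}
Let $A,A'\in\cA$, $x\in A\cap A'$ and $i\in I(A)$. If $\rho x\in O_i(A)$, then
$i\in I(A')$.
\end{lem}

\begin{proof}
If $i=4$ and $L\not\subset A$, then \eqref{determ} gives $L\not\subset A'$ and
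hence $L'\not\subset A'$. In every other case \eqref{determ} shows that the
chambers of $A$ which enter the condition for $i\in I(A)$ coincide with the
corresponding chambers of $A'$.
\end{proof}

In the plane $E=\{a+b+c=0\}$ consider the three vectors with
$(a,b,c)$-coordinates
\[
u_1=(2,-1,-1),\qquad u_2=(\mu-1,1,-\mu),\qquad u_3=(\nu-1,-\nu,1).
\]
No two of them are proportional, and
\begin{equation}\label{balance}
(1-\mu\nu)\,u_1+(1+\nu)\,u_2+(1+\mu)\,u_3=0 .
\end{equation}
The next lemma is the central computation.

\begin{lem}\label{key}
Let $A\in\cA$ and $0\neq v\in E$. Let $i\in I(A)$ be such that
$f_i(v)=\max_{j\in I(A)}f_j(v)$. Then:
\begin{enumerate}
\item $f_i(v)\geq0$, and $f_i(v)>0$ unless $v$ is a positive multiple of $u_1$,
$u_2$ or $u_3$;
\item $v\in O_i(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
The lines $a=0$, $b=0$ and $c=0$ cut $E$ into six closed sectors. In cyclic
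order, their boundary rays are spanned by
\begin{gather*}
v_1=(-1,1,0),\qquad v_2=(-1,0,1),\qquad v_3=(0,-1,1),\\
v_4=(1,-1,0),\qquad v_5=(1,0,-1),\qquad v_6=(0,1,-1).
\end{gather*}
We write $[v_j,v_l]$ for the sector between two consecutive rays, without the
origin. The forms take the following values:
\[
\begin{array}{c|cc|cc|cc}
&v_1&v_2&v_3&v_4&v_5&v_6\\ \hline
f_1&\mu&1&1-\mu&-\mu&-1&\mu-1\\
f_2&1&\nu&\nu-1&-1&-\nu&1-\nu\\ \hline
f_3&-q&q&2q&q&-q&-2q\\
f_4&-1&-\nu&1-\nu&1&\nu&\nu-1\\ \hline
f_5&p&-p&-2p&-p&p&2p\\
f_6&-\lambda&-1&\lambda-1&\lambda&1&1-\lambda\\
f_7&-w\mu&-w&\lambda-1&w\mu&w&1-\lambda
\end{array}
\]
All comparisons below are read off from this table, using \eqref{param} and
$w\mu<1<w$. We start with the three sectors on which only one coordinate is
negative.

On $[v_1,v_2]$ we have $a<0$. Both forms of the $a$-group are positive and
strictly exceed all forms of the other groups.

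On $[v_5,v_6]$ we have $c<0$, and the same holds for the three forms of the
$c$-group.

On $[v_3,v_4]$ we have $b<0$, and $f_3,f_4$ are positive. The form $f_4$
strictly exceeds all forms of the other groups, and $f_3$ strictly exceeds all
of them except $f_7$. By \eqref{sevenfour}, the maximum over $I(A)$ is attained
only in the $b$-group.

In the interior of each of the other three sectors two coordinates are negative.

On $[v_4,v_5]$ the $a$-group is negative. Either $I(A)$ contains one of $4,6,7$,
whose forms are positive on this sector, or it contains $3$ and $5$. The forms
$f_3,f_5$ are negative multiples of each other and vanish at $u_1$.

On $[v_6,v_1]$ the $b$-group is negative. Either $I(A)$ contains one of $2,5$,
whose forms are positive on this sector, or it contains $1$ and $6$, or it
contains $1$ and $7$. Here $f_1+f_6=(\mu-\lambda)b>0$, while $f_7=-wf_1$ and
$f_1(u_2)=0$.

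On $[v_2,v_3]$ the $c$-group is negative. Either $I(A)$ contains one of $1,3$,
whose forms are positive on this sector, or it contains $2$ and $4$. Here
$f_4=-f_2$ and $f_2(u_3)=0$.

This proves (1). It also proves that the coordinate which names the group of
$f_i$ is negative at $v$. To obtain (2) we must show that $\gamma(v)<0$ in three
cases.

If $i=6$, this follows from (1), since $f_6=-\gamma$ vanishes at none of the
$u_j$. If $i=7$, then $c<0$ and $c+\mu b\leq0$ at $v$, so
\[
\gamma=\big(1-\tfrac\lambda\mu\big)c+\tfrac\lambda\mu(c+\mu b)<0 .
\]
If $i=4$ and $L\subset A$, then $3\in I(A)$, so $f_4\geq f_3$ at $v$. As $b<0$,
this means $(\nu+q)c\leq(1-q)|b|$. Since $\nu+q>1$ and $1-q<\frac12<\lambda$, we
conclude that $c<\lambda|b|$, i.e. $\gamma<0$.
\end{proof}

The conclusion (2) is an open condition, which allows us to perturb the forms.
For $\varepsilon>0$ set $g_6=f_6$ and
\begin{gather*}
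g_3=f_3-\varepsilon a,\qquad g_1=f_1-\varepsilon b,\qquad
g_2=f_2-\varepsilon c,\\
g_5=f_5-\varepsilon a,\qquad g_7=f_7-\varepsilon b,\qquad
g_4=f_4-\varepsilon c.
\end{gather*}
For $A\in\cA$ define $\psi_A=\max_{i\in I(A)}g_i:\R^3\to\R$.

\begin{lem}\label{perturbed}
For all sufficiently small $\varepsilon,\theta\in(0,1)$ the following hold for
all $A,A'\in\cA$:
\begin{enumerate}
\item If $v\neq0$, $|h(v)|\leq\theta|v|$, $i\in I(A)$ and $g_i(v)=\psi_A(v)$,
then $v\in O_i(A)$;
\item If $v,v'$ are unit vectors with $|h(v)|\leq\theta$ and
$|v+v'|\leq\theta$, then $\psi_A(v)+\psi_{A'}(v')>0$;
\item $\psi_{A_j}(u_j)<0$ for $j=1,2,3$.
\end{enumerate}
\end{lem}

\begin{proof}
Only finitely many sets $I(A)$ and cones $O_i(A)$ occur. If (1) failed for a
sequence $\varepsilon,\theta\to0$, a limit of unit vectors would contradict
\lref{key}(2). If (2) failed for such a sequence, we would find $A,A'$ and a
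unit vector $v\in E$ with
\[
\max_{i\in I(A)}f_i(v)+\max_{i\in I(A')}f_i(-v)\leq0 .
\]
By \lref{key}(1), each of $v$ and $-v$ would be a positive multiple of some
$u_j$, which is impossible.

For (3) recall the choices made in Subsection \ref{chambers}. The set $I(A_1)$
consists of $3,5$ and an index of the $a$-group. The set $I(A_2)$ consists of
$1,7$ and indices of the $b$-group. The set $I(A_3)$ consists of $2,4$ and an
index of the $c$-group. In each case the two listed indices satisfy
$f_i(u_j)=0$ and $g_i(u_j)\leq-\varepsilon$. The others satisfy $f_i(u_j)<0$, as
seen in the proof of \lref{key}, and this persists for small $\varepsilon$.
\end{proof}

\subsection{Convexity}
Fix $\varepsilon$ and $\theta$ as in \lref{perturbed}. Choose $M\geq1$ such that
$|g_i(v)|\leq M|v|$ for all $i$ and $v$, and such that the ball of radius $1/M$
around $o$ in $\R^3$ lies in $C$. Then fix $\eta>0$ with $2M^2\eta<\theta$. We
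can write
\[
h-\eta g_i=\langle\xi_i,\cdot\rangle\qquad\text{on }\R^3 .
\]
Since $|\xi_i-o|\leq M\eta<1/M$, we have $\xi_i\in C$ and
$\langle\xi_i,o\rangle>0$. Consider the open set
$N=\{x\in V:|h(x)|<\theta|x|\}$.

\begin{lem}\label{concave}
For $x\in N$ the number $\varphi(x)=h(x)-\eta\psi_A(\rho x)$ does not depend on
the apartment $A\in\cA$ containing $x$. The function $\varphi:N\to\R$ is
continuous and locally concave.
\end{lem}

\begin{proof}
Let $x\in A\cap A'$. By \lref{perturbed}(1) and \lref{transfer}, each index of
$I(A)$ that realizes $\psi_A(\rho x)$ belongs to $I(A')$, and vice versa. Hence
$\psi_A(\rho x)=\psi_{A'}(\rho x)$, and the set $J$ of indices realizing this
maximum is the same for $A$ and $A'$.

Every $y\in V$ close enough to $x$ lies in a chamber containing $x$, so some
$A\in\cA$ contains both points. There are only seven forms $g_i$. Thus, for $y$
in a small ball around $x$, the maximum $\psi_A(\rho y)$ is realized by an index
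of $J$. On this ball \eqref{retr} gives
$\varphi=\min_{i\in J}\langle\xi_i,\cdot\rangle$, which is continuous and
concave.
\end{proof}

Now define two cones in $V$ by
\begin{align*}
U&=\{x: h(x)>M\eta|x|\}\cup\{x\in N:\varphi(x)>0\},\\
V\setminus Y&=\{x: h(x)<-M\eta|x|\}\cup\{x\in N:\varphi(x)<0\}.
\end{align*}
Then $U$ is open and $Y$ is closed. Since $|\eta\psi_A(v)|\leq M\eta|v|$ and
$M\eta<\theta$, we have for every $A\in\cA$, identified with $\R^3$,
\begin{equation}\label{trace}
Y\cap A=\{h\geq\eta\psi_A\},\qquad U\cap A=\{h>\eta\psi_A\}.
\end{equation}
In particular $U\subset Y$, and $Y\setminus U$ consists of $0$ and the zeros of
$\varphi$ in $N$. We set $X=Y\cap G$.

\begin{lem}\label{noanti}
The set $X$ contains no pair of antipodes.
\end{lem}

\begin{proof}
Suppose that $x,y\in X$ are antipodes, lying in $A,A'\in\cA$ respectively. Put
$z=\rho x+\rho y$. The midpoint of $x$ and $y$ in $V$ is $0$, so concavity and
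\eqref{retr} give $\langle\xi,z\rangle\leq0$ for all $\xi\in C$. Applied to the
ball of radius $1/M$ around $o$, this yields $|z|\leq-Mh(z)$. In particular
$h(x)+h(y)=h(z)\leq0$.

On the other hand $h(x)$ and $h(y)$ are at least $-M\eta$. Hence
$|h(x)|\leq M\eta<\theta$ and $|z|\leq2M^2\eta<\theta$. From \eqref{trace} and
\lref{perturbed}(2) we obtain
\[
h(z)\geq\eta\big(\psi_A(\rho x)+\psi_{A'}(\rho y)\big)>0,
\]
a contradiction.
\end{proof}

The passage from local to global convexity is the usual continuity argument.

\begin{prop}\label{convex}
The cone $Y$ is convex.
\end{prop}

\begin{proof}
Let $x,y\in Y$. For $s>0$ put $x_s=x+so$ and $y_s=y+so$, each sum being formed
in a fixed apartment of $\cA$ that contains $x$, respectively $y$. By
\eqref{trace} and $\langle\xi_i,o\rangle>0$ both points lie in $U$. Let $P$ be
the set of all $s>0$ for which the geodesic $x_sy_s$ of $V$ lies in $U$.

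The set $P$ is open. The geodesic $x_sy_s$ stays in the ball of radius
$\max\{|x|,|y|\}$ around $so$, so $P$ contains all large $s$.

Let $s>0$ be in the closure of $P$. Then $x_sy_s\subset Y$, and by \lref{noanti}
this geodesic does not pass through $0$. Let $Z$ be the closed set of its points
outside $U$. A point $z\in Z$ is an inner point of the geodesic, lies in $N$,
and satisfies $\varphi(z)=0$. Near $z$, the restriction of $\varphi$ to the
geodesic is non-negative and concave by \lref{concave}. It therefore vanishes
near $z$. Thus $Z$ is also open in the geodesic. As it misses the endpoints, it
is empty, and $s\in P$.

We conclude that $P=(0,\infty)$. Letting $s\to0$ we get $xy\subset Y$.
\end{proof}

\subsection{The radius}
It remains to estimate the radius and to raise the dimension.

\begin{proof}[Proof of \tref{example}]
We prove by induction on $n$ that $G$ has an $n$-dimensional closed convex
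subset $X$ with the following two properties, which imply (1) and (2).
\begin{enumerate}
\item[(i)] Some point $o\in X$ has no antipode in $X$.
\item[(ii)] There is a $\kappa\in(0,1]$ such that for every $y\in G$ some
$x\in X$ satisfies $\cos d(x,y)\leq-\kappa$.
\end{enumerate}

For $n=2$ take $X=Y\cap G$. It is closed and convex by \pref{convex}. It
contains a neighborhood of $o$, so it has dimension two. By \lref{noanti} it
contains no antipodes, which gives (i) and the last claim of the theorem.

By \lref{perturbed}(3) and \eqref{trace}, the vector $u_j$ of the apartment
$A_j$ belongs to $U$. Hence, for a small $\tau>0$, the image $\rho(Y)$ contains
the four vectors
\[
o,\qquad u_1-\tau o,\qquad u_2-\tau o,\qquad u_3-\tau o .
\]
They span $\R^3$, and by \eqref{balance} a linear combination of them with
positive coefficients is zero. So every unit vector of $\R^3$ makes an obtuse
angle with one of them. By compactness of $S^2$, this angle can be bounded from
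below by a constant larger than $\frac\pi2$. Since $\rho:G\to S^2$ is
$1$-Lipschitz, (ii) follows.

Now let $n\geq3$. The Coxeter graph of $G$ has an edge. Deleting a node that is
not on this edge, we find a vertex $v\in G$ whose link $S_v$ is a thick building
of dimension $n-1$ that satisfies the hypothesis of the theorem. Let
$X'\subset S_v$, $o\in X'$ and $\kappa$ be given by induction. The geodesics
from $v$ to a fixed antipode of $v$ fill a closed convex subset of $G$,
isometric to $S^0*S_v$ (see \cite[Subsection 4.1]{BL06}). The logarithmic map at
$v$ is a $1$-Lipschitz retraction of $G$ onto this subset
\cite[Subsection 2.2]{BL06}.

The set $X=S^0*X'$ is closed, convex and $n$-dimensional. All antipodes of $o$
in $S^0*S_v$ lie in $S_v$, so (i) holds. In view of the retraction it suffices
to check (ii) for $y\in S^0*S_v$. Let $y$ have latitude
$\beta\in[-\frac\pi2,\frac\pi2]$ over $y'\in S_v$. Choose $x'\in X'$ with
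$\cos d(x',y')\leq-\kappa$, and let $x\in X$ have latitude $-\beta$ over $x'$.
Then
\[
\cos d(x,y)\leq-\sin^2\beta-\kappa\cos^2\beta\leq-\kappa . \qedhere
\]
\end{proof}

\end{document}
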